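\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Cbb}{\mathbb C}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Tbb}{\mathbb T}
\newcommand{\Dbb}{\mathbb D}
\newcommand{\Rl}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\er}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Sg}{\mathcal U}

\begin{document}

\title[A topological reflection principle]{Maximum modulus sets and a topological reflection principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

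\subjclass[2020]{Primary 32A40, 32H40; Secondary 32D15, 32T40, 32V40, 46J15, 55M10}

\keywords{Ball algebra, maximum modulus set, Clark measure, topological dimension, angular derivative, reflection principle}

\begin{abstract}
Let $\varphi$ be a nonconstant function of norm one in the ball algebra of $\mathbb C^d$. The set $\{|\varphi|=1\}$ carries the singular parts of the Clark measures of $\varphi$, and its topological dimension is at most $d$. We prove that equality forces analyticity: every topological $d$-manifold in this set is real-analytic, $\varphi$ extends holomorphically across it, and what remains after removing all such manifolds has dimension at most $d-1$. More generally, consider a holomorphic map between real-analytic strictly pseudoconvex domains in $\mathbb C^d$ and $\mathbb C^m$, $m\le d$, which is continuous up to the boundary. We show that the set sent to the boundary has dimension at most $d+m-1$, and that the same reflection principle holds in this dimension. No differentiability at the boundary is assumed, either of the map or of the set.
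\end{abstract}

\maketitle

\section{Introduction}\label{s_int}

We write $B_d$ for the open unit ball in $\Cbb^d$ and $S_d$ for its boundary; thus $\Dbb=B_1$ and $\Tbb=S_1$. Unless stated otherwise, $d\ge2$. The ball algebra is denoted by $A(B_d)$, and \cite{Ru80} is our general reference for function theory in the ball. For a set $X$, the symbol $\dim X$ means its topological (covering) dimension. Manifolds have no boundary, and a subset is called a topological manifold if it is one in the induced topology.

\subsection{Clark measures and maximum modulus sets}
Let $\ph\in A(B_d)$ be nonconstant, with $\|\ph\|_\infty=1$. Its \textsl{maximum modulus set} is
\[
M(\ph)=\{\zeta\in S_d:\ |\ph(\zeta)|=1\}.
\]
For $\alpha\in\Tbb$, the Clark measure $\sigma_\alpha$ is the positive measure on $S_d$ with Poisson integral $\Rl\frac{\alpha+\ph}{\alpha-\ph}$. Aleksandrov and Doubtsov \cite{AD20} developed the theory of these measures on the sphere. In particular, they proved that the singular parts $\sigma_\alpha^s$ determine the essential norm of the composition operator with symbol $\ph$. The measure $\sigma^s_\alpha$ is concentrated on $\ph^{-1}(\alpha)$, so all singular parts live on $M(\ph)$.

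For $d=1$, the structure of $M(\ph)$ is governed by the Schwarz reflection principle: $\ph$ extends holomorphically across every open arc in $M(\ph)$, and the remaining points form a set of dimension zero. We obtain the corresponding statement in several variables.

\subsection{Maximum modulus sets of the largest dimension}
For $d\ge 2$, large metric size implies no regularity. By Aleksandrov's work on inner functions, $M(\ph)$ may have almost full measure \cite{Al84, Ru86}. Even a peak set may have Hausdorff dimension $2d-1$ \cite{He82}.

The topological size is more restricted. Duchamp and Stout \cite{DS81} proved that $\dim M(\ph)\le d$; equality holds for $\ph=z_1^2+\dots+z_d^2$. They also showed that if $\ph$ is of class $C^2$ up to the boundary and $M(\ph)$ is a smooth $d$-manifold, then this manifold is totally real and is foliated by interpolation manifolds. Nagel and Rosay \cite{NR91} discovered that such manifolds are in fact real-analytic. These structure theorems assume differentiability, while the dimension bound needs none. We show that the dimension alone is responsible for analyticity.

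\begin{theorem}\label{t_ball}
Let $\ph\in A(B_d)$ be nonconstant, with $\|\ph\|_\infty=1$.
\begin{itemize}
\item[(i)] Let $\Gamma\subset M(\ph)$ be a topological manifold of dimension $d$. Then $\Gamma$ is a totally real, real-analytic submanifold of $S_d$, it is open in $M(\ph)$, and $\ph$ extends holomorphically across every point of $\Gamma$.
\item[(ii)] The set $M(\ph)$ is the disjoint union of such a manifold, possibly empty, and a compact set of dimension at most $d-1$.
\end{itemize}
\end{theorem}

Note that the hypothesis in (i) does not prevent $\Gamma$, a priori, from being wildly embedded or from having positive measure on the sphere.

\subsection{Contact sets of holomorphic maps}
Theorem~\ref{t_ball} is a special case of a local result about maps. Let $1\le m\le d$, and let $D\subset\Cbb^d$ and $D'\subset\Cbb^m$ be domains. Let $S\subset\partial D$ and $S'\subset\partial D'$ be relatively open sets along which the domains are real-analytic and strictly pseudoconvex. For $m=1$, this just means that $D'$ lies on one side of the real-analytic curve $S'$. Consider a holomorphic map $f:D\to D'$ which is continuous on $D\cup S$. Its \textsl{contact set} is
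\[
M=\{x\in S:\ f(x)\in S'\}.
\]
Throughout the paper,
\[
N=d+m-1.
\]
Recall that a real submanifold of $\Cbb^d$ is generic if each of its tangent spaces spans $\Cbb^d$ over $\Cbb$.

\begin{df}\label{d_reg}
A point $p\in M$ is \textsl{regular} if $f$ extends holomorphically to a neighborhood of $p$, the set $M$ is a generic real-analytic $N$-manifold near $p$, and $f:M\to S'$ is a submersion at $p$ whose fiber is complex-tangential at $p$.
\end{df}

\begin{theorem}\label{t_main}
Let $f$ and $M$ be as above. Then
\begin{itemize}
\item[(i)] $\dim M\le N$;
\item[(ii)] every topological $N$-manifold in $M$ is open in $M$ and consists of regular points;
\item[(iii)] the points of $M$ that are not regular form a relatively closed set of dimension at most $N-1$.
\end{itemize}
\end{theorem}

For $m=d$, an $N$-manifold in $S$ is an open subset of $S$. In this case (ii) is the reflection principle of Lewy \cite{Le77} and Pinchuk \cite{Pi75}, in its version for continuous maps \cite{PK89, PT90}. For $m=1$, part (i) is the theorem of Duchamp and Stout. As far as we know, (i) is new for $1<m<d$, and (ii) and (iii) are new for all $m<d$. The essential difference from the case $m=d$ is that the set across which one reflects is not known in advance.

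\subsection*{Organization of the paper}
In Section~\ref{s_top} we prove the dimension bound and a maximum principle for sets that carry an $N$-dimensional cycle. The underlying vanishing lemma follows the Morse-theoretic argument of Andreotti and Frankel \cite{AF59}; cohomological vanishing was used for dimension bounds in \cite{DS81, St82}. In Section~\ref{s_ang} the maximum principle shows that the angular derivative of $f$ is finite and continuous on such sets. In Section~\ref{s_tan} we apply Pinchuk's scaling method and show that, at all small scales, $f$ is close to a quadratic model and the set is close to a whole plane. In Section~\ref{s_refl} we prove that these planes do not rotate as the scale decreases, and we finish the proof of Theorem~\ref{t_main}. The idea of reflecting tangent hyperplanes by the edge-of-the-wedge theorem is due to Webster \cite{We78}; see also \cite{PK89, NR91}. Section~\ref{s_app} contains examples and applications.

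\section{Contact sets and cohomology}\label{s_top}

We use \v Cech cohomology with integer coefficients; $H^j_c$ denotes cohomology with compact supports and $\widetilde H_j$ denotes reduced singular homology. The following facts about a locally closed subset $X$ of a Euclidean space are standard; see \cite{Br97, HW41}.
\begin{itemize}
\item[(C1)] $\dim X$ is the largest $j$ such that $H^j_c(V)\ne0$ for some open $V\subset X$.
\item[(C2)] Let $\dim X\le j$. Then $H^j_c(X)\to H^j_c(X')$ is onto for each closed $X'\subset X$. Also, $H^j_c(X)$ is generated by the images of the groups $H^j_c(V)$, where $V$ runs over any given open cover of $X$.
\item[(C3)] If $X$ is closed in an open cell $U$ of dimension $2d-1$, then $H^j_c(X)\cong \widetilde H_{2d-2-j}(U\setminus X)$. This duality is compatible with inclusions of cells.
\end{itemize}
In particular, $H^j_c(X)=0$ for every proper closed subset $X$ of $\Rbb^j$.

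\subsection{Local coordinates}
Put $n=d-1$ and $k=d-m$, so that $N=2d-1-k$. Points of $\Cbb^d$ are written as $P=(z,w)\in\Cbb^n\times\Cbb$. Likewise, $f=(g,h)$, where $g$ takes values in $\Cbb^{m-1}$.

Fix $p\in M$. After holomorphic changes of variables, $p=0$, $f(p)=0$, and the domains are given near the origin by $\rho<0$ and $\rho'<0$. Here
\begin{equation}\label{e_normal}
\rho=R(z,\bar z,\Rl w)-\Imm w,\quad R(z,\bar z,t)=|z|^2+c_0t^2+O(|(z,t)|^3),
\end{equation}
with $c_0>0$, and $\rho'$ is of the same form with a function $R'$. Near the origin, $R$ and $R'$ are real-analytic and strictly convex, and $\rho$ is strictly plurisubharmonic.

Replace $D$ by its intersection with a small ball centered at $p$. Then $D$ is convex and $f$ is continuous on $\overline D$. For a large constant $C_0$, the function $-\rho'+C_0(\rho')^2$ is subharmonic in the last variable near $f(\overline D)$. Put
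\[
\mu=\bigl(-\rho'+C_0(\rho')^2\bigr)\circ f .
\]
Then $\mu\ge|\rho'\circ f|$ on $\overline D$, and the zero set of $\mu$ is $M\cap\overline D$. At each point of $D$, the Levi form of $\mu$ is nonnegative on $\ker dg$, a complex subspace of dimension at least $k+1$.

\subsection{The dimension of the contact set}

\begin{lemma}\label{l_vanish}
Let $\Omega\subset D$ be a convex domain, and let $\psi\in C(\overline\Omega)$ be smooth and plurisubharmonic in $\Omega$. Put
\[
X=\{P\in\overline\Omega:\ \psi(P)+\mu(P)\le0\}.
\]
Then $H^j(X)=0$ for all $j\ge N$.
\end{lemma}
\begin{proof}
Let $V$ be a neighborhood of $X$. By continuity of \v Cech cohomology, it is enough to find a compact neighborhood $X'\subset V$ of $X$ with $H^j(X')=0$ for $j\ge N$.

Choose $\er>0$ such that $\psi+\mu\ge5\er$ on the part of $\overline\Omega$ outside some compact subset of $V$. Dilate $\Omega$ slightly about an interior point, obtaining $\Omega_1\supset\overline\Omega$, and transfer $\psi+\mu$ to $\Omega_1$ by the dilation. Add a nonnegative smooth strictly plurisubharmonic exhaustion of $\Omega_1$ which is less than $\er$ on $\overline\Omega$. If the dilation is close to the identity, the result is an exhaustion $\Phi$ of $\Omega_1$ with $\Phi<2\er$ on $X$ and $\Phi\ge5\er$ outside $V$. The Levi form of $\Phi$ has at least $k+1$ positive eigenvalues everywhere. After a small perturbation we may assume that $\Phi$ is a Morse function, with $\Phi>4\er$ outside $V$.

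Let $E$ be a complex subspace of dimension $k+1$ on which the Levi form is positive. A real subspace of $E$ on which the Hessian is negative contains no complex line, so its dimension is at most $k+1$. Hence all critical points have index at most $2d-(k+1)=N$.

Put $X'=\{\Phi\le c\}$, where $c\in(3\er,4\er)$ is a regular value. Up to homotopy, $\Omega_1$ is obtained from $X'$ by attaching cells of dimension at most $N$. Since $\Omega_1$ is contractible, $H^j(X')\cong H^{j+1}(\Omega_1,X')=0$ for $j\ge N$.
\end{proof}

A \textsl{cap} is a set of the form $\overline D\setminus Y$, where $Y$ is the intersection of $\overline D$ with a closed half-space. By strict convexity, each point of $S$ near $p$ has arbitrarily small neighborhoods in $\overline D$ that are caps.

\begin{proposition}\label{p_dim}
We have $\dim M\le N$.
\end{proposition}
\begin{proof}
The assertion is local, so we work near $p$. Let $\overline D\setminus Y$ be a small cap. Lemma~\ref{l_vanish} with $\psi=0$ applies to $M\cap\overline D$ and to $M\cap Y$. Therefore,
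\[
H^j_c(M\cap\overline D\setminus Y)=H^j(M\cap\overline D,M\cap Y)=0,\quad j>N.
\]
If the dimension of $M$ near $p$ were $j>N$, then (C1) and (C2) would provide a small cap for which this group is nonzero.
\end{proof}

\subsection{Carriers and a maximum principle}

\begin{df}\label{d_carrier}
A nonempty locally closed set $\Gamma\subset M$ is a \textsl{carrier} if there is a homomorphism $\mathfrak c:H^N_c(\Gamma)\to\Rbb/\Zbb$ which is nonzero on the image of $H^N_c(V)$ for every nonempty open $V\subset\Gamma$.
\end{df}

An open $N$-cell in $M$ is a carrier. So is every nonempty open subset of a carrier.

\begin{lemma}\label{l_carrier}
Every locally closed set $M'\subset M$ with $\dim M'=N$ contains a carrier.
\end{lemma}
\begin{proof}
By (C1), there are an open set $X\subset M'$ and a nonzero homomorphism $\mathfrak c:H^N_c(X)\to\Rbb/\Zbb$. Let $O$ be the union of the open sets $V\subset X$ such that $\mathfrak c$ vanishes on the image of $H_c^N(V)$. By (C2), $O$ has the same property, so $\Gamma=X\setminus O$ is nonempty. The exact sequence
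\[
H^N_c(O)\to H^N_c(X)\to H^N_c(\Gamma)\to0
\]
shows that $\mathfrak c$ descends to $H^N_c(\Gamma)$. If an open set $V\subset X$ meets $\Gamma$, then $\mathfrak c$ is nonzero on the image of $H^N_c(V)$, and hence on the image of $H^N_c(V\cap\Gamma)$.
\end{proof}

For $x\in M$ near $p$, define the \textsl{angular derivative}
\[
\lambda(x)=\liminf_{D\ni P\to x}\frac{\rho'(f(P))}{\rho(P)}\in[0,+\infty].
\]
For a smooth $d$-manifold in a maximum modulus set, one can bound $\lambda$ by attaching analytic disks and using Hopf's lemma. The next lemma replaces that argument.

\begin{lemma}\label{l_max}
Let $\Omega$ and $\psi$ be as in Lemma~\ref{l_vanish}. Let $\Sigma\subset\overline\Omega$ be a compact set which is the disjoint union of a carrier $\Gamma_0$ and a compact set $Y$. Assume that $\psi+\mu\le0$ on $\Sigma$ and that the restriction $H^{N-1}(\Sigma)\to H^{N-1}(Y)$ is onto. If $x\in\Gamma_0$ and $\psi=\beta\rho$ near $x$, where $\beta$ is continuous, then $\lambda(x)\le\beta(x)$.
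\end{lemma}
\begin{proof}
Let $X\supset\Sigma$ be the set from Lemma~\ref{l_vanish}. Suppose that $\lambda(x)>\beta(x)$. Then $\mu>\beta|\rho|$ at all points of $D$ near $x$. So there is a neighborhood $V$ of $x$, disjoint from $Y$, such that $X\cap V\subset M$. Consider the maps
\[
H^N_c(X\cap V)\to H^N_c(\Gamma_0\cap V)\to H^N_c(\Gamma_0)\to H^N(\Sigma).
\]
Their composition factors through $H^N(X)=0$. The first map is onto, by Proposition~\ref{p_dim} and (C2). The last one is injective, by the exact sequence of the pair $(\Sigma,Y)$. Thus the middle map is zero, contrary to Definition~\ref{d_carrier}.
\end{proof}

\section{Angular derivatives on carriers}\label{s_ang}

In Sections~\ref{s_ang}--\ref{s_refl}, we fix a carrier $\Gamma$ and a point $p\in\Gamma$, and we use the coordinates \eqref{e_normal}. Shrinking $\Gamma$, we assume that it is closed in a small coordinate ball $U\subset S$ about $p$.

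\subsection{Rescaling}
For $x=(z_x,w_x)\in S$ near $p$ and $r>0$, let $T_{x,r}$ be the complex affine map given by
\[
T_{x,r}^{-1}(P)=\Bigl(\frac{z-z_x}{r},\ \frac{-2i\,\partial\rho(x)(P-x)}{r^2}\Bigr).
\]
Put $\rho_{x,r}=r^{-2}\rho\circ T_{x,r}$. Strict convexity of $R$ gives a constant $c>0$ such that
\begin{equation}\label{e_convex}
\rho_{x,r}(z,w)\ge c|z|^2-\Imm w .
\end{equation}
The symbol $o(1)$ will always refer to the limit $(x,r)\to(p,0)$. By Taylor's formula, $\rho_{x,r}$ converges in this limit, locally uniformly with all derivatives, to
\[
\rho_0=|z|^2-\Imm w .
\]
Let $\Sg=\{\rho_0<0\}$ be the Siegel domain. The corresponding objects in $\Cbb^m$ are marked by primes.

Let $x_1\in S$, $(z_1,w_1)=T_{x,r}^{-1}x_1$ and $\theta=r_1/r$. If $(z_1,w_1)$, $\theta$ and $1/\theta$ stay bounded, then, locally uniformly,
\begin{equation}\label{e_trans}
T_{x,r}^{-1}T_{x_1,r_1}(z,w)=\bigl(z_1+\theta z,\ w_1+2i\theta\langle z,z_1\rangle+\theta^2w\bigr)+o(1).
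\end{equation}
We write $x[y]=T_{x,1}(0,iy)$. The map $(x,y)\mapsto x[y]$ is a diffeomorphism near $(p,0)$, and $\rho(x[y])=-y+O(y^2)$.

Let $\delta$ be the Carnot--Carath\'eodory metric on $S$. By \cite{NSW85},
\[
\delta(x,x_1)\asymp|x_1-x|+|\partial\rho(x)(x_1-x)|^{1/2}.
\]
Thus $\delta(x,x_1)=O(r)$ exactly when $T_{x,r}^{-1}x_1$ is bounded. For two such points, $\delta(x_1,x_2)=o(r)$ exactly when $T_{x,r}^{-1}x_1-T_{x,r}^{-1}x_2\to0$. We identify $\partial\Sg$, and bounded parts of $T_{x,r}^{-1}S$, with subsets of $\Rbb^{2d-1}$ through the coordinates $(z,\Rl w)$.

\subsection{Finiteness of the angular derivative}

\begin{lemma}\label{l_finite}
The function $\lambda$ is bounded on $\Gamma$ near $p$.
\end{lemma}
\begin{proof}
Let $\overline D\setminus Y$ be a small cap about $p$, and put $\Gamma_0=\Gamma\setminus Y$. Take a smooth function $\chi\ge0$ that vanishes near $p$ and exceeds $\mu$ on $Y$. For large $L$, the function $\psi=L\rho-\chi$ is plurisubharmonic in $D$. Also, $\psi+\mu\le0$ on $\Gamma_0\cup Y$. As $Y$ is convex, Lemma~\ref{l_max} gives $\lambda\le L$ on $\Gamma$ near $p$.
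\end{proof}

The next statement is a form of Julia's lemma. For $x\in S$ and $x'\in S'$, let $h_{x,x'}(w)$ be the last coordinate of $(T'_{x',1})^{-1}\circ f\circ T_{x,1}(0,w)$.

\begin{lemma}\label{l_julia}
There is $\tau>0$ such that, for $x\in\Gamma$ near $p$ and $0<y\le\tau$,
\[
|\rho'(f(x[y]))|\le(1+y/\tau)\lambda(x)y,\qquad |h_{x,f(x)}(iy)|\le4\lambda(x)y .
\]
\end{lemma}
\begin{proof}
For a small fixed $\tau$, all functions $h_{x,x'}$ with $x$ near $p$ are defined in the disk $|w-i\tau|<\tau$. By \eqref{e_convex} in the target,
\[
\Imm h_{x,x'}(w)\ge|\rho'(f(T_{x,1}(0,w)))|>0 .
\]
Harnack's inequality shows that $(2\tau-y)y^{-1}\Imm h_{x,x'}(iy)$ is nonincreasing in $y$.

Choose points $x_\nu[y_\nu]\to x$ realizing the lower limit $\lambda(x)$, and write $f(x_\nu[y_\nu])=x'_\nu[y'_\nu]$. Then $x'_\nu\to f(x)$, $h_{x_\nu,x'_\nu}(iy_\nu)=iy'_\nu$ and $y'_\nu/y_\nu\to\lambda(x)$. Passing to the limit in the monotonicity property, we obtain
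\[
\Imm h_{x,f(x)}(iy)\le(1+y/\tau)\lambda(x)y .
\]
This proves the first inequality. It also gives $|h'_{x,f(x)}(iy)|\le4\lambda(x)$, by the gradient estimate for positive harmonic functions. Since $h_{x,f(x)}(0)=0$, the second inequality follows.
\end{proof}

In particular, $0<\lambda(p)<\infty$. Applying a dilation $(z,w)\mapsto(\theta z,\theta^2w)$ in the target, we assume from now on that
\[
\lambda(p)=1 .
\]

For $x\in\Gamma$, put
\[
f_{x,r}=(T'_{f(x),r})^{-1}\circ f\circ T_{x,r},\qquad \Gamma_{x,r}=T_{x,r}^{-1}\Gamma .
\]
The last coordinate of $f_{x,r}$ is bounded at $(0,i)$, by Lemmas~\ref{l_finite} and \ref{l_julia}. By \eqref{e_convex}, its imaginary part is positive and controls the other coordinates. So every sequence $(x_\nu,r_\nu)\to(p,0)$ with $x_\nu\in\Gamma$ has a subsequence along which $f_{x,r}$ converges locally uniformly in $\Sg$ to a map $F$, and $\Gamma_{x,r}$ converges in the sense of Kuratowski to a closed set $\Gamma_\infty\subset\partial\Sg$. We call $(F,\Gamma_\infty)$ a \textsl{tangent pair}. The equality $\lambda(p)=1$ and Lemma~\ref{l_julia} imply that
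\begin{equation}\label{e_F}
\rho_0'\circ F\le\rho_0\ \text{ in }\Sg,\qquad \lim_{y\to0+}F(0,iy)=0 .
\end{equation}

\subsection{Continuity of the angular derivative}
By its definition, $\lambda$ is lower semicontinuous. On a carrier it is also upper semicontinuous.

\begin{proposition}\label{p_cont}
We have $\lambda(x)\to1$ as $x\to p$ within $\Gamma$.
\end{proposition}
\begin{proof}
Let $\Lambda<\infty$ be the upper limit, and suppose that $\Lambda>1$. Let $(F,\Gamma_\infty)$ be a tangent pair obtained with $x_\nu=p$. For $\xi\in\Gamma_\infty$, put
\[
J_\xi(y)=y^{-1}|\rho'_0(F(\xi+(0,iy)))|,\quad y>0 .
\]
Lemma~\ref{l_julia} and \eqref{e_F} give $J_\xi\le\Lambda$ and $J_0\equiv1$.

Normalize the Kobayashi distance in the Siegel domains so that vertical rays have length element $dy/y$. Then $\log|\rho_0'|$ is $1$-Lipschitz, hence $J_\xi$ is nonincreasing. The distance between $\xi+(0,iy)$ and $(0,iy)$ tends to zero as $y\to\infty$, hence $J_\xi(y)\to1$. Since $J_\xi$ is real-analytic, it cannot take the value $\Lambda$. Put $\omega(z,w)=|z|^2+(\Rl w)^2$. By compactness, for all sufficiently small $\er>0$,
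\begin{equation}\label{e_top}
J_\xi(1/2)\le\Lambda-3\er\quad\text{if }\xi\in\Gamma_\infty,\ \omega(\xi)\le1 .
\end{equation}

Define $e_0=2\omega-1+\rho_0-\rho_0^2$. On $\overline\Sg$, the Laplacian of $e_0\rho_0$ in the variable $w$ equals $2+2|\rho_0|$. The Levi form of $\rho_0$ is $|dz|^2$. So we can fix $\er$ such that \eqref{e_top} holds and $(\Lambda+\er e_0)\rho_0$ is strictly plurisubharmonic on $\overline\Sg\cap\{|P|\le3\}$. For $r=r_\nu$, put
\[
\beta=\Lambda+\er\,(2\omega-1+\rho_{p,r}-\rho_{p,r}^2)\circ T_{p,r}^{-1},\qquad \Omega=D\cap T_{p,r}\{|P|<3\}.
\]
If $\nu$ is large, then $\psi=\beta\rho$ is plurisubharmonic in the convex domain $\Omega$.

Let $\Gamma_0$ and $\Gamma_1$ be the parts of $\Gamma$ where $\omega\circ T_{p,r}^{-1}<1$ and $\omega\circ T_{p,r}^{-1}\le1$, respectively. Consider the cylinder
\[
\mathcal C=\{x[r^2y]:\ x\in\Gamma_1,\ 0\le y\le1/2\}\subset\overline\Omega .
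\]
Let $Y$ be the union of its top, where $y=1/2$, and its side, where $x\in\Gamma_1\setminus\Gamma_0$. Put $\Sigma=\Gamma_0\cup Y$. Both $\mathcal C$ and $Y$ deformation retract to the top. Since $Y\subset\Sigma\subset\mathcal C$, the restriction $H^{N-1}(\Sigma)\to H^{N-1}(Y)$ is onto.

On the side we have $\beta\ge\Lambda+\er/4+o(1)$, while $\mu\le(\Lambda+o(1))|\rho|$ by Lemma~\ref{l_julia}. On the top we have $\beta\ge\Lambda-2\er+o(1)$, while $\mu\le(\Lambda-3\er+o(1))|\rho|$ by \eqref{e_top}. On $\Gamma_0$, both $\psi$ and $\mu$ vanish. Thus $\psi+\mu\le0$ on $\Sigma$ for a large fixed $\nu$. Lemma~\ref{l_max} gives $\lambda\le\beta$ on $\Gamma_0$. So $\Lambda\le\beta(p)=\Lambda-\er$, a contradiction.
\end{proof}

\section{Tangent pairs}\label{s_tan}

\subsection{Quadratic models}
For $b,b'\in\Cbb^j$, we write $b\cdot b'=\sum b_\nu b'_\nu$.

\begin{df}\label{d_model}
A \textsl{model} is a map $F:\Sg\to\Sg'$ which, in suitable unitary coordinates $z=(a,b)\in\Cbb^{m-1}\times\Cbb^k$, has the form
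\[
F(a,b,w)=(a,\ w-i\,b\cdot b).
\]
We associate with it the real subspaces $Z=\Cbb^{m-1}\times\Rbb^k$ and $\Pi=\{0\}\times\Rbb^k$ of $\Cbb^n$.
\end{df}

For a model, $\rho_0-\rho_0'\circ F=2|\Imm b|^2$. So its contact set is $Z\times\Rbb\subset\Rbb^{2d-1}$, and $\Pi$ is the kernel of the first component of $F$ on $Z$. The models form a compact family.

\begin{lemma}\label{l_model}
Let $(F,\Gamma_\infty)$ be a tangent pair. Then either $\dim\Gamma_\infty<N$, or $F$ is a model and $\Gamma_\infty\subset Z\times\Rbb$.
\end{lemma}
\begin{proof}
Write $F=(G,H)$. By \eqref{e_F}, the function
\[
\Theta=\rho_0-\rho_0'\circ F=|z|^2-|G|^2+\Imm(H-w)
\]
is nonnegative. For fixed $z$, it is superharmonic in $w$. So if $\Theta(z,\cdot)$ has a zero, then it vanishes identically, and $\partial_wF(z,\cdot)\equiv(0,1)$. Let $Z$ be the set of all such $z$. By Lemma~\ref{l_julia}, Proposition~\ref{p_cont} and \eqref{e_trans}, $\Theta$ vanishes on the vertical rays over $\Gamma_\infty$. Hence $\Gamma_\infty\subset Z\times\Rbb$.

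Locally, $Z$ is the zero set of the real-analytic function $\Theta(\cdot,w)$, where $\Imm w$ is large. So $Z$ is a countable union of submanifolds. Let $L$ be a tangent space to one of them. The Hessian of $\Theta(\cdot,w)$ vanishes on $L$. Therefore its Levi form $|dz|^2-|dG|^2$ vanishes on $L\cap iL$, and $dG$ is injective on $L\cap iL$. It follows that
\[
\dim_\Rbb L=\dim_\Cbb(L+iL)+\dim_\Cbb(L\cap iL)\le n+m-1=N-1 .
\]
If the inequality is always strict, then $\dim\Gamma_\infty<N$.

Otherwise, $Z$ contains a generic submanifold of $\Cbb^n$ of dimension $N-1$, which is a set of uniqueness for holomorphic functions. Thus $\partial_wF\equiv(0,1)$. So $F=(G(z),w+iq(z))$ with $G$ and $q$ entire, and
\[
\Theta=|z|^2-|G(z)|^2+\Rl q(z)\ge0 .
\]
This forces $\deg q\le2$ and $\deg G\le1$. By \eqref{e_F}, $G(0)=0$ and $q(0)=0$. Since $\Theta\ge0$, the polynomial $q$ has no linear term. Hence $\Theta$ is a nonnegative quadratic form, and $Z$ is its kernel.

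The complex space $E=Z\cap iZ$ has dimension $m-1$. The linear map $G$ is a contraction, because the Levi form of $\Theta$ is nonnegative, and $G$ maps $E$ isometrically onto $\Cbb^{m-1}$. So $G=0$ on $E^\perp$. Choose unitary coordinates $(a,b)$ on $E\oplus E^\perp$ with $G=a$. Since $E\subset Z$, we have $\Theta=|b|^2+\Rl q(b)$. By Takagi's factorization, we may assume that $q=-\sum s_\nu b_\nu^2$ with $s_\nu\ge0$. As $\Theta\ge0$, all $s_\nu\le1$. As the kernel of $\Theta$ on $E^\perp$ has real dimension $k$, all $s_\nu=1$.
\end{proof}

\subsection{Absence of holes}
A tangent pair is \textsl{full} if $F$ is a model and $\Gamma_\infty=Z\times\Rbb$. By Lemma~\ref{l_model} and (C3),
\begin{equation}\label{e_acyclic}
\widetilde H_j(\Rbb^{2d-1}\setminus\Gamma_\infty)=0\quad\text{for }j\le k-1,
\end{equation}
unless $j=k-1$ and the pair is full. In that exceptional case, if $k\ge1$, the group is generated by the unit sphere of $Z^\perp$.

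\begin{proposition}\label{p_full}
Every tangent pair is full.
\end{proposition}
\begin{proof}
If $k=0$, then $\Gamma$ is open in $S$, and the assertion follows from Lemma~\ref{l_model}. Let $k\ge1$. By (C3), the homomorphism $\mathfrak c$ defines a linking homomorphism
\[
\lk:\widetilde H_{k-1}(U\setminus\Gamma)\to\Rbb/\Zbb .
\]
Every neighborhood of $p$ contains a cycle on which $\lk\ne0$.

All cycles below are reduced. Call a singular chain \textsl{$(K,r)$-good} if its support has $\delta$-diameter at most $Kr$ and lies at $\delta$-distance at least $r/K$ from $\Gamma$. Call a pair $(x,r)$, $x\in\Gamma$, \textsl{linked} if there is a cycle with $\lk\ne0$ whose image under $T_{x,r}^{-1}$ lies in the ball of radius $2$ about the origin of $\Rbb^{2d-1}$, at Euclidean distance at least $1/2$ from $\Gamma_{x,r}$.

\smallskip
\textit{Step 1: good cycles.}
Fix $K$ and $0\le j\le k-1$. Consider nonzero $(K,r_\nu)$-good $j$-cycles $\mathfrak z_\nu$ that shrink to $p$, with $r_\nu\to0$. If $\delta(\mathfrak z_\nu,\Gamma)/r_\nu\to\infty$, then we rescale at a point of $\mathfrak z_\nu$ and fill the cycle inside a Euclidean ball. So these cycles bound $(K',r_\nu)$-good chains, with $K'$ independent of $\nu$.

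Now suppose that points $x_\nu\in\Gamma$ lie within distance $O(r_\nu)$ of $\mathfrak z_\nu$, and that $(x_\nu,r_\nu)$ generates a tangent pair $(F,\Gamma_\infty)$. For large $\nu$, the rescaled cycles lie in one finite polyhedron in $\Rbb^{2d-1}\setminus\Gamma_\infty$, and the homology of this polyhedron is finitely generated. If \eqref{e_acyclic} holds, then they all bound in one compact subset of $\Rbb^{2d-1}\setminus\Gamma_\infty$. Such a subset stays away from $\Gamma_{x_\nu,r_\nu}$, so again the $\mathfrak z_\nu$ bound $(K',r_\nu)$-good chains. In the exceptional case, the rescaled cycles are, for the same reason, homologous in the complement of $\Gamma_{x_\nu,r_\nu}$ to multiples of the unit sphere of $Z^\perp$.

Passing to subsequences, we draw two conclusions.
\begin{itemize}
\item[(A)] For every $K$ there is $K'$ such that, for small $r$ and $j\le k-2$, each $(K,r)$-good $j$-cycle near $p$ bounds a $(K',r)$-good chain.
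\item[(B)] Let $j=k-1$ and $\lk\mathfrak z_\nu\ne0$ for all $\nu$. Then there are points $x_\nu\in\Gamma$ within distance $O(r_\nu)$ of $\mathfrak z_\nu$. For any choice of such points, all tangent pairs along $(x_\nu,r_\nu)$ are full, and $(x_\nu,r_\nu)$ is linked for large $\nu$.
\end{itemize}

\smallskip
\textit{Step 2: there are linked pairs arbitrarily close to $(p,0)$.}
No set $\Gamma_\infty$ is the whole of $\Rbb^{2d-1}$. So there is $K_1$ such that, for small $r$, each point of $S$ near $p$ is within distance $K_1r$ of a point whose distance from $\Gamma$ is at least $r/K_1$.

Take a $k$-chain $\Delta$ in a small neighborhood of $p$ with $\lk\partial\Delta\ne0$. Let $r<\delta(\partial\Delta,\Gamma)$ be small, and subdivide $\Delta$ into simplices of $\delta$-diameter at most $r$. We define a chain map $\pi$ on their faces $\mathfrak s$ of dimension at most $k-1$, by induction on the dimension. If $\delta(\mathfrak s,\Gamma)\ge r$, put $\pi\mathfrak s=\mathfrak s$. Any other vertex is moved as in the previous paragraph. For any other face, let $\pi\mathfrak s$ be a good chain with boundary $\pi\partial\mathfrak s$, provided by (A); we take $\pi\mathfrak s=0$ if this boundary is zero.

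There is a constant $K$, independent of $\Delta$ and $r$, such that for each $k$-simplex $\mathfrak s$ of $\Delta$ the cycle $\pi\partial\mathfrak s$ is $(K,r)$-good and lies within distance $Kr$ of $\mathfrak s$. The cycle $\partial\Delta=\pi\partial\Delta$ is an integer combination of these cycles. So $\lk\ne0$ on one of them. Now let $\Delta$ shrink to $p$ and apply (B).

\smallskip
\textit{Step 3: propagation.}
By (B), there is $r_0>0$ with the following property. If $(x,r)$ is linked, $\delta(x,p)\le r_0$ and $r\le r_0$, then $(x_1,r_1)$ is linked whenever $x_1\in\Gamma$, $\delta(x,x_1)\le r$ and $r/2\le r_1\le2r$.

Start with a linked pair $(x,r)$ from Step~2, with $\delta(x,p)\le r_0/2$ and $r\le r_0$. Increase the radius to $r_0$, move the center to any $x_1\in\Gamma$ with $\delta(x_1,p)\le r_0/2$, and then decrease the radius. This shows that all pairs near $(p,0)$ are linked. One more application of (B) proves the proposition.
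\end{proof}

For $x\in\Gamma$, choose a model $F_{x,r}$ that is nearest to $f_{x,r}$ in the uniform norm on a fixed small ball about $(0,i)$. Let $Z(x,r)$ and $\Pi(x,r)$ be its subspaces. By Proposition~\ref{p_full}, $f_{x,r}=F_{x,r}+o(1)$ on compact subsets of $\Sg$. Also, on bounded sets, each of $\Gamma_{x,r}$ and $Z(x,r)\times\Rbb$ lies within distance $o(1)$ of the other.

We measure the distance between subspaces by the norm of the difference of the orthogonal projections. The change of variables \eqref{e_trans} alters neither $Z$ nor the derivative of the first component of a tangent map. Hence
\begin{equation}\label{e_slow}
\|\Pi(x_1,r/2)-\Pi(x,r)\|=o(1)\quad\text{if }x_1\in\Gamma,\ \delta(x,x_1)=O(r).
\end{equation}
These small changes could still accumulate over infinitely many scales. We exclude this in the next section.

\section{Reflection}\label{s_refl}

\subsection{Reflection of tangent hyperplanes}
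Let $\rho(P,Q)$ be the holomorphic function with $\rho(P,\overline P)=\rho(P)$. Explicitly, for $P=(z,w)$ and $Q=(z^*,w^*)$,
\[
\rho(P,Q)=R\Bigl(z,z^*,\frac{w+w^*}{2}\Bigr)-\frac{w-w^*}{2i}.
\]
The functions
\[
\Xi=\Bigl(\frac{z+z^*}{2},\frac{z-z^*}{2i}\Bigr)\in\Cbb^{2n},\qquad t=\frac{w+w^*}{2}
\]
are holomorphic coordinates on the hypersurface $\{\rho(P,Q)=0\}$. They are real when $Q=\overline P$. We use the identification $\Cbb^n=\Rbb^{2n}$, under which $\Xi=z$ in that case. Define $\rho'(P',Q')$ in the same way.

Given $P\in D$ near $p$ and a small vector $\gamma\in\Cbb^{m-1}$, define $Q'=(\gamma,h^*)$ and $Q$, both near the origin, by the equations
\begin{equation}\label{e_segre}
\begin{gathered}
\rho'(f(P),Q')=0,\qquad \rho(P,Q)=0,\\
[\partial_P\rho(P,Q)]=[\partial_P\rho'(f(P),Q')].
\end{gathered}
\end{equation}
Here the derivatives are taken with $Q$ and $Q'$ fixed, and the brackets denote projective classes of covectors. The first equation determines $h^*$ as a holomorphic function of $(P,\gamma)$. Since the Levi form of $S$ is nondegenerate, the map $(P,Q)\mapsto(P,[\partial_P\rho(P,Q)])$ sends a neighborhood of the origin in $\{\rho(P,Q)=0\}$ biholomorphically onto a neighborhood of $(0,[dw])$. So $Q$ is a holomorphic function of $(P,\gamma)$ on the open set where the last class in \eqref{e_segre} is defined and is close to $[dw]$. The same is then true of $\Xi$ and $t$.

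Let $\Pi_0\subset\Rbb^{2n}$ be a real $k$-plane, identified isometrically with $\Rbb^k$. Let $\ell:\Cbb^{2n}\to\Cbb^k$ be the complexification of the orthogonal projection onto $\Pi_0$. Define a holomorphic map $\Psi(P,\gamma)=(u,s)\in\Cbb^{N-1}\times\Cbb$ by
\[
u=(u',u''),\quad u'=\Bigl(\frac{g+\gamma}{2},\frac{g-\gamma}{2i}\Bigr),\quad u''=\ell\,\Xi,\quad s=\frac{h+h^*}{2}.
\]
Both the source and the target of $\Psi$ have dimension $N$. We will invert $\Psi$ on a wedge with edge $\Rbb^N$.

Let $x\in\Gamma$. Introduce rescaled variables by
\[
P=T_{x,r}\widehat P,\qquad Q=\overline T_{x,r}\widehat Q,\qquad Q'=\overline{T'}_{f(x),r}\widehat Q',
\]
where the bar conjugates the coefficients. In particular, $\gamma=\overline{g(x)}+r\widehat\gamma$. Put $u_x=(g(x),\ell z_x)\in\Rbb^{N-1}$ and $s_x=\Rl h(x)$. The last coordinate of $T'_{f(x),r}(z,w)$ has the form $h(x)+r\,\kappa_1\cdot z+r^2\kappa_2w$, where $\kappa_1=o(1)$ and $\kappa_2=1+o(1)$. Let $l_x$ be the complexification of the real linear form $z\mapsto\Rl(\kappa_1\cdot z)$, and put
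\begin{equation}\label{e_hat}
\Xi=z_x+r\widehat\Xi,\qquad u=u_x+r\widehat u,\qquad s=s_x+r\,l_x(\widehat u')+r^2\widehat s .
\end{equation}
These affine substitutions have real coefficients.

In the rescaled variables, the equations \eqref{e_segre} keep their form, with $\rho_{x,r}$, $\rho'_{f(x),r}$ and $f_{x,r}$ in place of $\rho$, $\rho'$ and $f$. The complexified functions $\rho_{x,r}(P,Q)$ converge locally uniformly to $z\cdot z^*-(w-w^*)/2i$, and similarly in the target. For the model in Definition~\ref{d_model}, the limit equations have the unique, nondegenerate solution
\begin{equation}\label{e_limit}
z^*=(\gamma,b),\qquad t=s=w-i\,a\cdot\gamma-i\,b\cdot b .
\end{equation}
So the rescaled map $\widehat\Psi$ is eventually defined on every compact subset of $\Sg\times\Cbb^{m-1}$. There it differs by $o(1)$ from the map $\widehat\Psi_0$ given by \eqref{e_limit} for the model $F_{x,r}$.

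Call $(x,r)$ \textsl{transversal} if $\|\Pi(x,r)-\Pi_0\|\le1/2$. Then $\ell$ is invertible on $\Pi(x,r)$, and the inverse has norm at most $2$. Formula \eqref{e_limit} gives the following properties of the model in this case.
\begin{itemize}
\item[(M1)] $\widehat\Psi_0$ is a polynomial automorphism of $\Cbb^N$, and these automorphisms form a compact family.
\item[(M2)] If $\widehat u$ is real and $\Imm\widehat s>0$, then at the preimage of $(\widehat u,\widehat s)$ the vector $\widehat\Xi$ is real, and $\widehat P=(z,\widehat s+i|z|^2)$ with $z\in Z(x,r)$. If $\widehat u=0$, then $z=0$.
\item[(M3)] As a function of $(\widehat u,\widehat s)$, the vector $\widehat\Xi$ satisfies $\partial\widehat\Xi/\partial\widehat u''=(\ell|_{\Pi(x,r)})^{-1}$.
\end{itemize}
Consequently, for transversal pairs near $(p,0)$, the map $\widehat\Psi$ has a holomorphic inverse, equal to $\widehat\Psi_0^{-1}+o(1)$, on a fixed complex neighborhood of the set
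\[
\{\widehat u\in\Rbb^{N-1},\ |\widehat u|\le1,\ |\Rl\widehat s|\le1,\ 1/4\le\Imm\widehat s\le2\}.
\]
We call the corresponding branch of $\Psi^{-1}$ the \textsl{standard branch} of $(x,r)$. By compactness, all these statements are uniform with respect to $\Pi_0$. Let $\mathcal B(x,r)$ be the set of real points $(u,s)$ with $|\widehat u|\le1$ and $|\widehat s|\le1$.

\subsection{Continuation of the inverse map}

\begin{lemma}\label{l_cont}
There is a constant $C_1$ with the following property. Let $x\in\Gamma$, let $(x,r)$ be close to $(p,0)$, and put $\Pi_0=\Pi(x,r)$ and $r_\nu=2^{-\nu}r$. Assume that $(x',r_\nu)$ is transversal whenever $1\le\nu\le j$, $x'\in\Gamma$ and $\delta(x,x')\le2C_1r$.

Then, for each $(u,s)\in\mathcal B(x,r)$, the standard branch of $(x,r)$ continues analytically along the segment $\{(u,s+iy):r_j^2/4\le y\le r^2\}$. For $r_\nu^2/4\le y\le r_\nu^2$, the continuation is the standard branch of a pair $(x_\nu,r_\nu)$, where $x_\nu\in\Gamma$, $\delta(x,x_\nu)\le2C_1r$ and $(u,s)\in\mathcal B(x_\nu,r_\nu)$. If $(u,s)=(u_x,s_x)$, one can take $x_\nu=x$ for all $\nu$.
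\end{lemma}
\begin{proof}
Let $(P,\gamma)$ be the value of the standard branch of $(x,r)$ at $(u,s+ir_1^2)$. By (M1) and (M2), $T_{x,r}^{-1}P=\xi+(0,i/4)+o(1)$, where $\xi$ is a point of $Z(x,r)\times\Rbb$ with a uniform bound. By Proposition~\ref{p_full}, there is $x_1\in\Gamma$ with $T_{x,r}^{-1}x_1=\xi+o(1)$. Then $\delta(x,x_1)\le C_1r$, with a uniform constant $C_1$. For $(u,s)=(u_x,s_x)$ we have $\xi=0$, and we take $x_1=x$.

Now use the variables rescaled by $(x_1,r_1)$. By \eqref{e_trans}, $\widehat P=(0,i)+o(1)$. Since $u$ is real, $\gamma=\overline{g(P)}$. So $\widehat\gamma$ is the conjugate of the first component of $f_{x_1,r_1}(\widehat P)$, and $\widehat\gamma=o(1)$. Hence $\widehat\Psi(\widehat P,\widehat\gamma)=(0,i)+o(1)$, which shows that $(u,s)\in\mathcal B(x_1,r_1)$. As $(x_1,r_1)$ is transversal, $\widehat\Psi$ is injective on a fixed neighborhood of $((0,i),0)$. Therefore the standard branches of $(x,r)$ and $(x_1,r_1)$ have the same germ at $(u,s+ir_1^2)$.

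Repeat the argument with $(x_1,r_1)$ in place of $(x,r)$, keeping $\Pi_0$ fixed, and so on. The distances $\delta(x_\nu,x_{\nu+1})\le C_1r_\nu$ add up to at most $2C_1r$.
\end{proof}

Given $r_*>0$, call $(x,r)$ \textsl{admissible} if $x\in\Gamma$ and $\delta(x,p)+4C_1r\le r_*$.

\begin{proposition}\label{p_rot}
If $r_*$ is small enough, then every admissible pair satisfies the hypothesis of Lemma~\ref{l_cont} for all $j$.
\end{proposition}
\begin{proof}
We prove by induction on $j$ that, for all admissible pairs,
\begin{equation}\label{e_ind}
\|\Pi(x,2^{-\nu}r)-\Pi(x,r)\|\le1/4,\qquad 0\le\nu\le j .
\end{equation}
This is trivial for $j=0$. Below, $\er=\er(r_*)$ is a common bound for the errors denoted above by $o(1)$, so $\er\to0$ as $r_*\to0$. Neither $\er$ nor the constants $C$ depend on $j$.

Assume \eqref{e_ind}, and fix an admissible pair $(x,r)$. If $x'\in\Gamma$ and $\delta(x,x')\le2C_1r$, then $(x',r/2)$ is admissible. By \eqref{e_ind} and \eqref{e_slow}, the hypothesis of Lemma~\ref{l_cont} holds with $j+1$ in place of $j$. So it only remains to prove \eqref{e_ind} for $j+1$.

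The continuations given by Lemma~\ref{l_cont} depend continuously on the vertical segment, so they define one branch of $\Psi^{-1}$. In the variables rescaled by $(x,r)$, put
\[
X(v,s)=\widehat\Xi\bigl(\widehat\Psi^{-1}((0,v),s)\bigr),\qquad y_0=4^{-j-2}.
\]
This function is holomorphic near the set
\[
v\in\Rbb^k,\quad |v|\le1,\quad |\Rl s|\le1,\quad y_0\le\Imm s\le2 .
\]
At height $y=\Imm s$, it comes from a standard branch whose scale is comparable to $r\sqrt y$. So (M2), \eqref{e_hat} and Cauchy's inequalities give
\begin{equation}\label{e_apriori}
|\Imm X|\le C\er\sqrt y,\qquad |\partial_v^2\partial_sX|\le Cy^{-3/2}
\end{equation}
on this set.

For fixed real $v$, the function $\Imm X(v,\cdot)$ is harmonic in the rectangle. It is bounded by $C\er\sqrt{y_0}$ on the bottom side and by $C\er$ on the other sides. When $|\Rl s|\le1/2$, the harmonic measure of the other sides is at most $Cy$. So the first estimate in \eqref{e_apriori} improves to
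\[
|\Imm X(v,s)|\le C\er(\sqrt{y_0}+y),\qquad |\Rl s|\le1/2 .
\]
Put $e(y)=\sqrt{y_0/y}+\sqrt y$. The gradient estimate in the disk $|s-iy|\le y/2$ gives
\[
|\partial_sX(v,iy)|\le C\er\,e(y)\,y^{-1/2},\qquad 4y_0\le y\le1,\quad |v|\le1 .
\]
Apply Taylor's formula in $v$ with step $\sqrt{\er\,e(y)\,y}$, using the second estimate in \eqref{e_apriori}. We get
\[
|\partial_v\partial_sX(0,iy)|\le C\sqrt{\er\,e(y)}\,/y .
\]
Since $\int_{y_0}^1\sqrt{e(y)}\,dy/y\le8$, it follows that
\[
|\partial_vX(0,iy)-\partial_vX(0,i)|\le C\sqrt\er,\qquad 4y_0\le y\le1 .
\]
By (M3) and the last assertion of Lemma~\ref{l_cont}, the matrix $\partial_vX(0,4^{-\nu}i)$ is within $C\er$ of $(\ell|_{\Pi(x,2^{-\nu}r)})^{-1}$ for $0\le\nu\le j+1$. For $\nu=0$, this operator is the inclusion of $\Pi(x,r)$ into $\Rbb^{2n}$. Comparing the ranges, we obtain
\[
\|\Pi(x,2^{-\nu}r)-\Pi(x,r)\|\le C\sqrt\er,\qquad 0\le\nu\le j+1 .
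\]
The right-hand side is at most $1/4$ if $r_*$ is small.
\end{proof}

\subsection{Holomorphic extension}

\begin{theorem}\label{t_carrier}
Every carrier is open in $M$ and consists of regular points.
\end{theorem}
\begin{proof}
Let $\Gamma$ and $p$ be as above. Fix an admissible pair $(p,r)$ and put $\Pi_0=\Pi(p,r)$. By Proposition~\ref{p_rot} and Lemma~\ref{l_cont}, its standard branch continues to all points $(u,s+iy)$ with $(u,s)\in\mathcal B(p,r)$ and $0<y\le r^2$. Each germ is a standard branch at a scale comparable to $\sqrt y$. By \eqref{e_hat}, it is holomorphic in a ball of radius $cy$, with $c>0$ fixed. Since the centers form a convex set, the germs fit together. After decreasing $c$, we obtain a holomorphic right inverse $(P,\gamma)$ of $\Psi$ on the wedge
\[
W=\{(u,s):\ (\Rl u,\Rl s)\in\operatorname{int}\mathcal B(p,r),\ \ |\Imm u|<c\Imm s<cr^2\}.
\]

At a point of $W$, both $P$ and $\overline Q$ are within distance $C\sqrt{\Imm s}$ of the same point $x_\nu\in\Gamma$. Hence $|\Imm\Xi|+|\Imm t|\le C\sqrt{\Imm s}$. By the reflection form of the edge-of-the-wedge theorem \cite{Ru71}, a holomorphic function on a wedge whose imaginary part tends to zero uniformly at the edge extends holomorphically across the edge. So $\Xi$ and $t$ extend to a neighborhood of the origin of $\Cbb^N$. By the last assertion of Lemma~\ref{l_cont}, they vanish at the origin. Now $P$ is a holomorphic function of $(\Xi,t)$, and $\gamma$ is a linear function of $u'$. Thus the map $(u,s)\mapsto(P,\gamma)$ extends holomorphically and sends the origin to $(p,0)$.

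The rescaling by $(p,r_\nu)$ has determinant $r_\nu^{N+1}$ both in the variables $(P,\gamma)$ and in the variables $(u,s)$. By (M1), the Jacobian of our map is therefore bounded away from zero at the points $(0,ir_\nu^2)$. So the map is biholomorphic near the origin. Its inverse $(u,s)$ is holomorphic near $(p,0)$ and agrees with $\Psi$ on the image of $W$. The definition of $\Psi$ expresses $f$ through $u'$ and $s$: the vector $g$ is linear in $u'$, and $h=s+iR'(g,\gamma,s)$. These formulas give a holomorphic map near $(p,0)$ which equals $f(P)$ on a nonempty open subset of $D\times\Cbb^{m-1}$. Since $D$ is convex, the identity theorem shows that $f$ extends holomorphically to a neighborhood of $p$.

It remains to describe $M$. The maps $f_{p,r}$ converge to a model as $r\to0$. In the coordinates of this model,
\begin{align*}
g&=a+O(|z|^2+|w|),\\
h&=w-i\,b\cdot b+O(|z|^3+|z||w|+|w|^2).
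\end{align*}
The restriction of $-\rho'\circ f$ to $S$ is a nonnegative real-analytic function of $(z,\Rl w)$ with zero set $M$. For $\Rl w=0$, it equals $2|\Imm b|^2+O(|z|^3)$. So its $k$ partial derivatives in $\Imm b$ define a real-analytic $N$-manifold $\mathcal N$ that contains $M$ near $p$. The space $T_p\mathcal N$ is spanned by $Z$ and a vector with $\Rl w\ne0$. Hence $\mathcal N$ is generic near $p$, and $df$ maps $T_p\mathcal N$ onto $T_0S'$ with kernel $\Pi$.

Finally, the intersection of $\Gamma$ with a small cell of $\mathcal N$ about $p$ is closed in that cell and has nonzero $H^N_c$. So it is the whole cell, and $\Gamma=M=\mathcal N$ near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Part (i) is Proposition~\ref{p_dim}. A topological $N$-manifold is a union of open cells, so Theorem~\ref{t_carrier} gives (ii). By (ii), the regular points form an open subset of $M$. If its complement had dimension $N$, it would contain a carrier by Lemma~\ref{l_carrier}, contrary to Theorem~\ref{t_carrier}. This proves (iii).
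\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_ball}]
Apply Theorem~\ref{t_main} to $\ph:B_d\to\Dbb$. Here $N=d$, and a generic submanifold of $\Cbb^d$ of dimension $d$ is totally real.
\end{proof}

\section{Examples and applications}\label{s_app}

\subsection{Sharpness}
The bound $N$ is attained for all $m\le d$. For $m=d$, take the identity map of the ball. For $k=d-m\ge1$, define $f:B_d\to B_m$ by
\[
f(a,b)=\tfrac{3\sqrt3}{2}\,(b\cdot b)\,a,\qquad (a,b)\in\Cbb^m\times\Cbb^k .
\]
Its contact set is given by $|a|^2=1/3$, $|b|^2=2/3$ and $b\in\Tbb\cdot\Rbb^k$. It has dimension $2m-1+k=N$.

One dimension lower, there is no analyticity even for $m=1$. By Rudin's theorem \cite{Ru78}, every compact subset of a complex-tangential $C^1$ submanifold of $S_d$ is a peak set, and such submanifolds of dimension $d-1$ may be nowhere real-analytic.

The bound in Theorem~\ref{t_ball}(ii) is also sharp. Let $\chi$ be a function of norm one in the disk algebra whose maximum modulus set is a proper closed arc, and put $\ph=\chi(z_1^2+\dots+z_d^2)$. Then the points of $M(\ph)$ that are not regular form the spheres of dimension $d-1$ lying over the endpoints of the arc.

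\subsection{Clark measures}
In the next two corollaries, all functions are nonconstant elements of the ball algebra of norm one. Let $M_{\mathrm{sing}}(\ph)$ be the compact set of points of $M(\ph)$ that are not regular; thus $\dim M_{\mathrm{sing}}(\ph)\le d-1$. The slice measures of $\sigma_\alpha$ are the Clark measures of the restrictions of $\ph$ to the complex lines through the origin.

\begin{corollary}\label{c_clark}
For every $\alpha\in\Tbb$, the measure $\sigma_\alpha^s$ is supported on $M_{\mathrm{sing}}(\ph)$. Every other point $\zeta\in M(\ph)$ is an atom of the corresponding slice measure of $\sigma_{\ph(\zeta)}$.
\end{corollary}
\begin{proof}
The regular points of $\ph^{-1}(\alpha)$ form a real-analytic manifold of dimension $d-1<2d-2$. So almost every complex line through the origin misses them. Since $\sigma_\alpha$ is the integral of its slice measures \cite[Section~2]{AD20}, they form a set of $\sigma_\alpha$-measure zero. The second assertion holds because the slice function is holomorphic near $\zeta$, and so has a finite angular derivative there.
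\end{proof}

\subsection{Rigidity}
The first statement below was obtained in \cite{DS81} for functions of class $C^2$ with a common smooth maximum modulus set.

\begin{corollary}\label{c_rigid}
\begin{itemize}
\item[(i)] If $\dim\bigl(M(\ph_1)\cap M(\ph_2)\bigr)=d$, then $d\ph_1\wedge d\ph_2\equiv0$ in $B_d$.
\item[(ii)] If $d=2$ and $M(\ph)$ disconnects some connected open subset of $S_2$, then $\ph$ extends holomorphically across a real-analytic surface in $M(\ph)$.
\end{itemize}
\end{corollary}
\begin{proof}
(i) By Lemma~\ref{l_carrier}, the intersection contains a carrier $\Gamma$. By Theorem~\ref{t_carrier}, $\Gamma$ is a totally real $d$-manifold across which both functions extend. Both differentials vanish on the complex-tangential hyperplane of each tangent space of $\Gamma$. So $d\ph_1\wedge d\ph_2$ vanishes at all points of $\Gamma$, which is a set of uniqueness.

(ii) A set of dimension at most one does not disconnect a connected three-dimensional manifold \cite{HW41}. So $\dim M(\ph)=2$, and Theorem~\ref{t_ball} applies.
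\end{proof}

\begin{corollary}\label{c_bundle}
Let $f:B_d\to B_m$, $m\le d$, be holomorphic and continuous up to the boundary. Let $\Gamma$ be a compact topological manifold of dimension $d+m-1$ in its contact set. Then $\Gamma$ is real-analytic, and $f:\Gamma\to S_m$ is a smooth fiber bundle with complex-tangential fibers. In particular, a compact topological $d$-manifold can lie in a maximum modulus set in $S_d$ only if it is smoothable and fibers over the circle.
\end{corollary}
\begin{proof}
By Theorem~\ref{t_main}, $f:\Gamma\to S_m$ is a submersion of a compact real-analytic manifold, with complex-tangential fibers. Apply Ehresmann's fibration theorem.
\end{proof}

\end{document}
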